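\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{proposition*}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\et}{\text{\'et}}

\begin{document}

\title[Gersten conjecture for algebraic cobordism]{Gersten conjecture with finite coefficients for algebraic cobordism, and Cousin complexes of the motivic sphere over one-dimensional base schemes}
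\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Gersten conjecture with arbitrary finite coefficients, including powers of the residue characteristic, for algebraic cobordism, Landweber exact theories and Morava K-theories on essentially smooth local schemes over any discrete valuation ring of mixed characteristic. For smooth curves over number rings we obtain it integrally. For the motivic sphere over $\Z_{(p)}$ or $\Z_p$, with $p$ odd, we compute all cohomology of the Cousin complexes away from $2$. It is the $E_2$-page of the classical Adams--Novikov spectral sequence modulo permanent cycles.
\end{abstract}

\maketitle

\section{Introduction}

Over a field, every cohomology theory represented by a motivic spectrum $E$ satisfies the Gersten conjecture. That is, for an essentially smooth local scheme $U$ the Cousin complexes
\begin{equation}\label{eq:Cous}
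0\to E_{a,b}(U)\to E_{a,b}(U^{(0)})\to\bigoplus_{x\in U^{(1)}}E^x_{a-1,b}(U_x)\to\bigoplus_{x\in U^{(2)}}E^x_{a-2,b}(U_x)\to\cdots
\end{equation}
are acyclic. Over a one-dimensional base, Druzhinin \cite{Dru} proved acyclicity on the generic fibre of $U$. It follows that \eqref{eq:Cous} can have cohomology only at the first and third terms, and this does happen for spectra supported on the closed fibre \cite{DKO}. There remains the question of what these two groups are for the theories that one uses.

We answer it for the standard oriented theories with finite coefficients, and for the sphere over the simplest bases. Throughout, $V$ is a discrete valuation ring whose fraction field $F$ has characteristic $0$ and whose residue field $k$ has characteristic $p>0$.

\begin{theorem*}[Theorem \ref{th:even}]
Let $U$ be an essentially smooth local $V$-scheme. Let $E$ be $\MGL$, a Landweber exact spectrum, a Morava K-theory, or any other even spectrum in the sense of Definition \ref{def:even}.
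\begin{enumerate}
\item For every $m\geq1$, the complexes \eqref{eq:Cous} for $E/m$ are acyclic.
\item The complexes for $E$ itself are acyclic if the rational Quillen and Milnor K-groups of the function field of the closed fibre of $U$ agree. This holds if that field has transcendence degree at most $1$ over $\F_p$.
\end{enumerate}
\end{theorem*}

\subsection{Gersten conjecture in mixed characteristic}
The closest earlier results are the following.
\begin{enumerate}
\item For K-theory with finite coefficients, the theorem is due to Gillet \cite{Gil} and Gillet--Levine \cite{GiLe} away from $p$, and to Geisser--Levine \cite{GeLe} at $p$. For motivic cohomology see Geisser \cite{Gei}. Our way of lifting classes, by rigidity away from $p$ and by symbols at $p$, comes from these works.
\item For general $\A^1$-invariant theories there are conditional or partial exactness results \cite{SS,Pan,Dru,DKO}.
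\item Smoothness cannot be replaced by regularity. Counterexamples for K-theory of ramified regular local rings are given in \cite{Fel} with finite coefficients and in \cite{OAI} integrally.
\item Bachmann and Hopkins \cite{BH} proved the Hopkins--Morel isomorphism at the characteristic. They also computed the $p$-complete cobordism groups and stable stems of fields of characteristic $p$. Our results at $p$ depend on their isomorphism.
\end{enumerate}
We do not prove the integral conjecture for arbitrary residue fields. As far as we know, it is open even for the K-theory of $V$.

\subsection{Key construction and applications}
The geometric part of the article is one framed homotopy. It needs no assumption on the theory and no regularity.

\begin{proposition*}[Proposition \ref{prop:key}]
Let $U$ be a noetherian local scheme, let $Z\neq\emptyset$ be the vanishing locus of a function $f$, and let $E\in\SH(U)$. If a class in $E_{a,b}(Z)$ extends to an \'etale neighbourhood of $Z$, then its Gysin image in $E_{a-2,b-1}(U)$ is zero.
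\end{proposition*}

For the sphere not every class extends, and we determine the resulting cohomology exactly. Let $\Ext^{s,t}=\Ext^{s,t}_{\MU_*\MU}(\MU_*,\MU_*)_{(p)}$ be the $E_2$-page of the $p$-local Adams--Novikov spectral sequence. Let $P^{s,t}\subset\Ext^{s,t}$ be the subgroup of permanent cycles, including those hit by differentials.

\begin{theorem*}[Theorem \ref{th:sphere}]
Let $p$ be odd and let $k$ be algebraic over $\F_p$. Assume that the ramification index of $V$ is prime to $p$, or that $k$ is algebraically closed. Then
\[
\ker\bigl(\one_{2b-s-2,\,b-1}(V)\to\one_{2b-s-2,\,b-1}(F)\bigr)[\tfrac12]\;\cong\;\Ext^{s,2b}/P^{s,2b}
\]
for all $s,b\in\Z$. These groups make up all the cohomology of the Cousin complexes of $\one[\frac12]$ on $\Spec V$.
\end{theorem*}

The relation between motivic stems and the Adams--Novikov spectral sequence over algebraically closed fields is due to Levine \cite{Lev}; see also \cite{GWX}. The zeroth stem over $\Z$ is computed by R\"ondigs \cite{Ron}. We do not treat the $2$-primary part.

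\subsection{Proof strategy and overview}
Section \ref{sec:supp} reduces the cohomology of \eqref{eq:Cous} to the image of the Gysin map of the closed fibre. Section \ref{sec:key} constructs the homotopy. Section \ref{sec:lift} lifts classes from the closed fibre to the henselisation, and Section \ref{sec:Cous} combines these results.

Section \ref{sec:sphere} treats the sphere. To see that a residue is a permanent cycle, we evaluate the \'etale realisation on one Galois element, chosen in Appendix \ref{app:Kum} so that its Kummer character is the valuation. For the converse, we realise a permanent cycle over a cyclotomic field and take a transfer.

\subsection{Conventions}
We write $v$ for the valuation of $V$, $\pi$ for a uniformiser, and $V^h$ for the henselisation. An essentially smooth scheme is a noetherian finite-dimensional limit of smooth schemes along affine \'etale maps. We write $X^{(c)}$ for the set of points of codimension $c$, and $X_x$ for the local scheme at $x$.

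For a motivic spectrum $E$, put $E_{a,b}(X)=[\Sigma^{a,b}\one_X,E_X]$. For a closed subset $Z\subset X$, the groups with supports fit into the exact sequence
\[
E^Z_{a,b}(X)\to E_{a,b}(X)\to E_{a,b}(X-Z)\xrightarrow{\partial}E^Z_{a-1,b}(X).
\]
A unit $u$ on $X$ defines a class $[u]\in\one_{-1,-1}(X)$. Products of such classes, including the empty product, are called \emph{symbols}.

The subcategory $\SH(S)_{\geq n}$ is generated under colimits and extensions by the spectra $\Sigma^{a,b}\Sigma^\infty X_+$ with $X$ smooth and $a-b\geq n$. Voevodsky's effective covers and slices are denoted by $f_n$ and $s_n$, and $L_*$ is the Lazard ring.

\section{Supports and even spectra}\label{sec:supp}

\subsection{Thom classes and the Cousin complex}
Let $i\colon Z\to X$ be the vanishing locus of a function $f$. The map $X/(X-Z)\to\A^1/\mathbb G_m$ given by $f$ defines a class $\theta_f\in\one^Z_{-2,-1}(X)$, which equals $\partial[f]$ up to sign. By the localisation theorem, $E\wedge X/(X-Z)\simeq i_*i^*E$. So multiplication by $\theta_f$ defines a map
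\begin{equation}\label{eq:theta}
\theta_f\colon E_{a,b}(Z)\to E^Z_{a-2,b-1}(X),
\end{equation}
natural in $E$ and $X$. If $x\in E_{a,b}(X)$, this map sends $x|_Z$ to the product $\theta_f\cdot x$. The \emph{Gysin map} is the composite of \eqref{eq:theta} with the map that forgets supports.

For an essentially smooth local $V$-scheme $U$ with closed fibre $Z$, put
\[
G_{a,b}(U,E)=\operatorname{im}\bigl(E^Z_{a,b}(U)\to E_{a,b}(U)\bigr).
\]

\begin{proposition}\label{prop:DKO}
Let $E\in\SH(V)$. The cohomology of \eqref{eq:Cous} is $G_{a,b}(U,E)$ at the first term, $G_{a-1,b}(U,E)$ at the third term, and zero elsewhere.
\end{proposition}
\begin{proof}
By \cite[Theorem 1.2]{DKO}, which over $V$ rests on the theorem of \cite{Dru}, the complex \eqref{eq:Cous} is quasi-isomorphic to
\[
E_{a,b}(U)\to E_{a,b}(U-Z)\to E^Z_{a-1,b}(U).
\]
The claim follows from the exact sequence of supports.
\end{proof}

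\subsection{Results used}
Let $H\Z$ be Spitzweck's motivic cohomology spectrum \cite{Spi18}. Let $HA$ be its version with coefficients in an abelian group $A$, and put $H^{i,j}(X,A)=(HA)_{-i,-j}(X)$.

\begin{itemize}
\item[(R1)] Let $S$ be the spectrum of a field or of a discrete valuation ring, let $E\in\SH(S)_{\geq n}$, and let $X$ be essentially smooth over $S$. Then $E_{a,b}(X)=0$ for $a-b<n-1-\dim X$. This is the stable connectivity theorem; see \cite[Theorem 1.7]{DKO} and the references there.
\item[(R2)] The spectrum $H\Z$ is stable under base change, and it equals $s_0\one$ over $V$ and over fields \cite{Spi18,BEM}. On essentially smooth schemes it represents $0$ in negative weights, $\Z$ in weight $0$ and $\mathbb G_m[-1]$ in weight $1$. For $i\colon\Spec k\to\Spec V$ there is an isomorphism $i^!H\Z\simeq\Sigma^{-2,-1}H\Z$ \cite[Theorem 7.4]{Spi18}.
\item[(R3)] Let $X$ be local and essentially smooth over $V$ or over a field. Then $H^{i,j}(X,A)=0$ for $i>j$ \cite[Corollary 4.4]{Gei}. If a prime $\ell$ is invertible on $X$, there are natural isomorphisms $H^{i,j}(X,\Z/\ell)\cong H^i_{\et}(X,\mu_\ell^{\otimes j})$ for $i\leq j$ \cite[Theorem 1.1(4)]{BEM}.
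\item[(R4)] Let $Z$ be local and essentially smooth over a field of characteristic $p$. Then $H^{j,j}(Z,\Z)$ is generated by symbols \cite[Proposition 10, Theorem 13]{Ker}, and $H^{i,j}(Z,\Z/p)=0$ for $i\neq j$ \cite{GeLe}.
\end{itemize}

\subsection{Even spectra}

\begin{definition}\label{def:even}
A spectrum $E\in\SH(V)$ is \emph{even} if, for each $n\in\Z$,
\[
f_nE\in\SH(V)_{\geq n-1}\quad\text{and}\quad s_nE\simeq\Sigma^{2n,n}HA_n
\]
for some abelian group $A_n$.
\end{definition}

\begin{example}\label{ex:even}
(1) By \cite{BH}, the quotient of $\MGL$ by polynomial generators of $L_*$ is $H\Z$. Hence $\MGL$ is even with $A_n=L_n$, and $f_n\MGL$ is a colimit of spectra $\Sigma^{2i,i}\MGL$ with $i\geq n$; see \cite[Theorem 3.1, proof of Corollary 5.9]{Spi20}.

(2) By the same isomorphism, Landweber exact spectra are even; see \cite{Spi12}, \cite[Lemma 8.11]{Hoy} and \cite[Remarks 3.2, 5.10]{Spi20}.

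(3) Even spectra are closed under $\Sigma^{2i,i}$, sums and sequential colimits. By (R2), $[HA,HA']=\operatorname{Hom}(A,A')$. So the cofibre of a map of even spectra is even if the map is injective on each $A_n$. Thus quotients and localisations of $\MGL_{(p)}$ by $p$ and by polynomial generators are even. These include the truncated Brown--Peterson spectra and the Morava K-theories.
\end{example}

We use the following \emph{d\'evissage}. Let $E$ be even, and let $X$ be essentially smooth over $V$ or $k$. The group $E_{a,b}(X)$ is the colimit of the groups $(f_nE)_{a,b}(X)$ as $n\to-\infty$. For fixed $(a,b)$ these groups vanish when $n\gg0$, by (R1). The same holds with supports and for $E/m$. So a natural transformation between such cohomology groups is bijective on $E$, respectively $E/m$, as soon as it is bijective on all $s_nE$, respectively all $s_nE/m$.

\begin{lemma}\label{lm:purity}
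Let $X$ be essentially smooth over $V$, with closed fibre $Z$. If $E$ is even, then $\theta_\pi\colon E_{a,b}(Z)\to E^Z_{a-2,b-1}(X)$ is an isomorphism. The same holds for $E/m$.
\end{lemma}
\begin{proof}
By (R2), we may regard $\theta_\pi\colon H\Z_k\to\Sigma^{2,1}i^!H\Z$ as an endomorphism of $H\Z_k=s_0\one_k$. Since $[s_0\one_k,H\Z_k]=[\one_k,H\Z_k]=\Z$, this endomorphism is determined by the image of $1$. That image is $\pm\partial[\pi]$, which generates
\[
(H\Z)^{\Spec k}_{-2,-1}(V)=F^\times/V^\times .
\]
So the endomorphism is invertible. The functors $i^*$ and $i^!$ commute with colimits and with essentially smooth base change. This proves the lemma for all $HA$, and d\'evissage gives the general case.
\end{proof}

\section{Contracting homotopy for the Gysin map}\label{sec:key}

Let $S\subset\A^1_X$ be a closed subscheme that is finite over $X$. Then $S$ is closed in $\PP^1_X$ and does not meet infinity. Excision, forgetting supports and the suspension isomorphism for $(\PP^1,\infty)$ give a map
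\[
\operatorname{tr}\colon E^S_{a-2,b-1}(\A^1_X)\to E_{a,b}(X),
\]
which is compatible with base change. This is the transfer that underlies Voevodsky's framed correspondences \cite{GP}.

If $S$ lies over a closed subset $Z\subset X$, the same construction takes values in $E^Z_{a,b}(X)$. Let $t$ be the coordinate on $\A^1$. For $\tau\in\mathcal O(X)$ and $y\in E^Z_{a,b}(X)$, the homotopy $t-\lambda\tau$ shows that
\begin{equation}\label{eq:graph}
\operatorname{tr}(\theta_{t-\tau}\cdot y)=y.
\end{equation}

The next proposition is a framed form of the classical combination of a transfer with the Chinese remainder theorem; compare \cite{Gil}.

\begin{proposition}\label{prop:key}
Let $U=\Spec R$ be a noetherian local scheme, let $f$ lie in the maximal ideal, and let $Z$ be its vanishing locus. Let $U^h$ be the henselisation of $U$ along $Z$. For every $E\in\SH(U)$ and $x\in E_{a,b}(U^h)$, the Gysin image of $x|_Z$ in $E_{a-2,b-1}(U)$ is zero.
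\end{proposition}
\begin{proof}
Step 1) \emph{A finite compactification.}
By continuity, $x$ is defined on an \'etale $U$-scheme $U'$ with $U'\times_UZ=Z$. Let $z$ be the closed point of $Z$. Every open neighbourhood of $z$ in $U'$ contains $Z$. So we may shrink $U'$ to a standard \'etale scheme. Then $U'$ is open in
\[
\overline U=\Spec R[t]/(P)\subset\A^1_U,
\]
where $P$ is monic and $P'$ is invertible on $U'$.

The scheme $\overline U$ is semi-local. Let $Y$ be the union of $\overline U-U'$ and the closed points of $\overline U$ other than $z$, with the reduced structure. Replace $U'$ by $\overline U-Y$.

Let $Z_2\subset U'$ be the vanishing locus of $f^2$. It is finite over $U$, hence closed in $\overline U$, and it is disjoint from $Y$. Choose $g\in\mathcal O(\overline U)$ with
\[
g|_{Z_2}=f,\qquad g|_Y=1.
\]
On a neighbourhood of $Z$ we have $g=f(1+fr)$ with $1+fr$ invertible. The only closed point at which $g$ vanishes is $z$, so every zero of $g$ lies in this neighbourhood. Thus the vanishing locus of $g$ is $Z$. The homotopy $f(1+\lambda fr)$, restricted to a neighbourhood of $Z\times\A^1$, gives $\theta_g=\theta_f$ in $\one^Z_{-2,-1}(U')$.

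Step 2) \emph{The homotopy.}
Let $\tau\in\mathcal O(U')$ be the image of $t$. Write $P=(t-\tau)Q$ over $U'$, so that $Q(\tau)=P'(\tau)$ is invertible. Let $N\subset\A^1_{U'}$ be the open subscheme where $Q$ is invertible. The map $N\to\A^1_U$ is \'etale. The preimage of $\overline U$ in $N$ is the graph of $\tau$, which maps isomorphically onto $U'$.

Put $g_\lambda=(1-\lambda)g+\lambda$, and let $S\subset\overline U\times\A^1$ be its vanishing locus. Then $S$ is finite over $U\times\A^1$. It lies in $U'\times\A^1$, because $g_\lambda=1$ on $Y\times\A^1$. Hence $N\times\A^1$ is an \'etale neighbourhood of $S$ in $\A^1_{U\times\A^1}$. Pulling $g_\lambda$ and $x$ back along the projection $N\to U'$, we obtain
\[
c=\theta_{t-\tau}\cdot\theta_{g_\lambda}\cdot x\;\in\;E^S_{a-4,b-2}(N\times\A^1)\cong E^S_{a-4,b-2}(\A^1_{U\times\A^1}).
\]

Step 3) \emph{The two ends.}
Let $c_0$ and $c_1$ be the restrictions of $c$ to $\lambda=0$ and $\lambda=1$. The support of $c_1$ is empty. By homotopy invariance, $\operatorname{tr}(c_0)=0$ in $E_{a-2,b-1}(U)$.

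The support of $c_0$ lies over $Z$, so $\operatorname{tr}(c_0)$ is also defined in
\[
E^Z_{a-2,b-1}(U)\cong E^Z_{a-2,b-1}(U').
\]
The base change of $c_0$ to $\A^1_{U'}$ is supported in $N$, and therefore equals $\theta_{t-\tau}\cdot\theta_g\cdot x$. By \eqref{eq:graph}, we get $\operatorname{tr}(c_0)=\theta_g\cdot x=\theta_f\cdot x$. The claim follows.
\end{proof}

\section{Lifting from the closed fibre}\label{sec:lift}

In this section $E$ is even, and $U$ is an essentially smooth local $V$-scheme with closed fibre $Z\neq\emptyset$. The henselisation $U^h$ along $Z$ is again local and essentially smooth.

\begin{proposition}\label{prop:ell}
For a prime $\ell\neq p$ and $r\geq1$, the map $(E/\ell^r)_{a,b}(U^h)\to(E/\ell^r)_{a,b}(Z)$ is bijective.
\end{proposition}
\begin{proof}
For $H\Z/\ell$ this follows from (R3) and Gabber's affine base change theorem \cite{Gab}. It follows for $HA/\ell^r$ by extensions and colimits, and for $E/\ell^r$ by d\'evissage.
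\end{proof}

\begin{lemma}\label{lm:symb}
Let $M$ be $\one/p^r$ or $\one_{(p)}$. Suppose that, for every $n$, the group $(s_nE\wedge M)_{*,*}(Z)$ is generated by products of symbols with classes pulled back from $(s_nE\wedge M)_{2n+\epsilon,n}(V)$, where $\epsilon\in\{0,1\}$. Then $(E\wedge M)_{a,b}(U)\to(E\wedge M)_{a,b}(Z)$ is surjective.
\end{lemma}
\begin{proof}
The obstruction to lifting a class in $(s_nE\wedge M)_{2n+\epsilon,n}(V)$ to $f_nE\wedge M$ lies in
\[
(f_{n+1}E\wedge M)_{2n+\epsilon-1,n}(V).
\]
By (R1), this group has a finite filtration whose terms are subquotients of groups $H^{i,j}(V,B)$ with $j\geq1$ and $i\geq2j$. These vanish by (R3). Symbols lift from $Z$ to $U$, since $U$ is local. Therefore
\[
(f_nE\wedge M)_{a,b}(U)\to(s_nE\wedge M)_{a,b}(Z)
\]
is surjective for all $n$.

Any class in $(E\wedge M)_{a,b}(Z)$ comes from $f_nE\wedge M$ for some $n$. After we subtract a class that lifts to $U$, it comes from $f_{n+1}E\wedge M$. By (R1), we reach zero after finitely many steps.
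\end{proof}

\begin{proposition}\label{prop:p}
For $r\geq1$, the map $(E/p^r)_{a,b}(U)\to(E/p^r)_{a,b}(Z)$ is surjective.
\end{proposition}
\begin{proof}
We have $HA_n/p^r\simeq HB\oplus\Sigma HB'$, where $B=A_n/p^r$ and $B'=A_n[p^r]$. Both groups have bounded exponent, so they are direct sums of cyclic $p$-groups. By (R3) and (R4), the group $H^{i,j}(Z,\Z/p^e)$ vanishes for $i\neq j$ and is generated by symbols for $i=j$. So Lemma \ref{lm:symb} applies.
\end{proof}

\begin{proposition}\label{prop:int}
Let $K$ be the function field of $Z$, and suppose that $H^{i,j}(K,\Q)=0$ for $i<j$. Then $E_{a,b}(U^h)\to E_{a,b}(Z)$ is surjective.
\end{proposition}
\begin{proof}
Let $i<j$. The group $H^{i,j}(Z,\Z)$ embeds in $H^{i,j}(K,\Z)$, so it is torsion. By (R4) it is uniquely $p$-divisible. Hence it vanishes $p$-locally. Also by (R4), the group $H^{j,j}(Z,\Z)$ has no $p$-torsion. Thus
\[
H^{*,*}(Z,A_{(p)})=\bigoplus_jH^{j,j}(Z,\Z)\otimes A_{(p)}
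\]
for every $A$, and Lemma \ref{lm:symb} applies with $M=\one_{(p)}$.

So the cokernel of $E_{a,b}(U^h)\to E_{a,b}(Z)$ is a torsion group without $p$-torsion. It embeds in a homotopy group of the cone of $E(U^h)\to E(Z)$. By Proposition \ref{prop:ell}, that group is uniquely $\ell$-divisible for every $\ell\neq p$. Hence the cokernel is zero.
\end{proof}

\section{Cousin complexes of even spectra}\label{sec:Cous}

\begin{theorem}\label{th:even}
Let $E\in\SH(V)$ be even, and let $U$ be an essentially smooth local $V$-scheme.
\begin{enumerate}
\item For every $m\geq1$, the complexes \eqref{eq:Cous} for $E/m$ are acyclic.
\item Suppose that the function field $K$ of the closed fibre satisfies $K^M_*(K)_\Q\cong K_*(K)_\Q$. Then the complexes for $E$ are acyclic.
\end{enumerate}
\end{theorem}
\begin{proof}
By Proposition \ref{prop:DKO}, we must show that the groups $G_{a,b}$ vanish. This is clear if the closed fibre $Z$ is empty. Otherwise $G_{a,b}$ is the image of the Gysin map, by Lemma \ref{lm:purity}. By Proposition \ref{prop:key}, it is enough that all classes on $Z$ lift to $U^h$.

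In case (1), split $E/m$ into primary parts and apply Propositions \ref{prop:ell} and \ref{prop:p}. In case (2), the decomposition
\[
K_n(K)_\Q=\bigoplus_jH^{2j-n,j}(K,\Q)
\]
shows that Proposition \ref{prop:int} applies.
\end{proof}

By theorems of Quillen \cite{Qui} and Harder \cite{Har}, the hypothesis of (2) holds if $K$ has transcendence degree at most $1$ over $\F_p$. Beilinson conjectured that it holds for every field of characteristic $p$.

\begin{corollary}
Let $R$ be an unramified regular local ring of mixed characteristic $(0,p)$, and let $E\in\SH(\Z_{(p)})$ be even. Then $(E/m)_{a,b}(R)\to(E/m)_{a,b}(\operatorname{Frac}R)$ is injective for all $m\geq1$.
\end{corollary}
\begin{proof}
By Popescu's theorem, $R$ is a filtered colimit of essentially smooth local $\Z_{(p)}$-algebras $R_i$. A class in the kernel comes from a class on some $R_i$ that vanishes on a non-empty open subscheme of $\Spec R_i$. That class is zero by Theorem \ref{th:even}.
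\end{proof}

\section{Cousin complexes of the sphere}\label{sec:sphere}

In this section $p$ is odd and $k$ is algebraic over $\F_p$.

\subsection{The Adams--Novikov tower}
Let $I$ be the fibre of $\one\to\MGL$, and let $J$ be the fibre of the topological unit $\mathbb S\to\MU$. Write $I^s$ and $J^s$ for their smash powers. Put
\[
C^s_b=\pi_{2b-s}(\MU\wedge J^s)_{(p)}.
\]
This is the normalised cobar complex, so $H^s(C^\bullet_b)=\Ext^{s,2b}$. We use three standard facts \cite{Rav}: the group $\Ext^{s,2b}$ is finite for $s>0$; it vanishes unless $p-1$ divides $b$; and $\Ext^{0,*}=P^{0,*}=\Z_{(p)}$ is concentrated in degree $0$.

The $\MGL$-module $\Sigma^s\MGL\wedge I^s$ is a sum of modules $\Sigma^{2i,i}\MGL$, with the same basis and cobar differential as in topology \cite{NSO}. In particular it is even.

\begin{lemma}\label{lm:conv}
Let $X$ be the spectrum of a nonreal field or of $V^h$, and let $M$ be $\one$ or $\one/m$. For fixed $(a,b)$, the inverse system $\{(I^n\wedge M)_{a,b}(X)[\frac12]\}_n$ is pro-zero.
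\end{lemma}
\begin{proof}
The relation $(1+\langle-1\rangle)\eta=0$ holds over $\Z$ \cite{DI}. Over a nonreal field, the summand of $\one[\frac12]$ on which $\langle-1\rangle=-1$ vanishes. Both $k$ and $\operatorname{Frac}V^h$ are nonreal, the latter because $1-p$ is a square in $V^h$. By localisation, this summand also vanishes over $V^h$. Hence $\eta=0$ in $\SH(X)[\frac12]$.

The unit of $\MGL$ extends to a map $\one/\eta\to\MGL$ whose cofibre lies in $\SH(X)_{\geq2}$ \cite[\S3]{Hoy}. So there is a cofibre sequence
\[
\Sigma^{1,1}\one\to I\to I',\qquad I'\in\SH(X)_{\geq1},
\]
in which the composite $\Sigma^{1,1}\one\to I\to\one$ is $\eta$. After inverting $2$, the map $I\to\one$ therefore factors through $I'$. Then $I^{n+r}\to I^n$ factors through $(I')^{\wedge r}\wedge I^n\in\SH(X)_{\geq r}$. The claim follows from (R1).
\end{proof}

\begin{corollary}\label{cor:sph}
Let $s\geq0$.
\begin{enumerate}
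\item The map $\theta_\pi\colon(I^s)_{a,b}(k)\to(I^s)^{\Spec k}_{a-2,b-1}(V)$ is bijective after inverting $2$.
\item For an odd prime $\ell\neq p$, the map $(\one/\ell)_{a,b}(V^h)\to(\one/\ell)_{a,b}(k)$ is bijective.
\end{enumerate}
\end{corollary}
\begin{proof}
By excision, we may replace $V$ by $V^h$ in (1). In each case, consider the cone of the comparison map as a functor of the spectrum. It vanishes on all $\MGL\wedge I^n$, by Lemma \ref{lm:purity} and Proposition \ref{prop:ell}. So its homotopy groups are constant along the tower $\{I^n\}$. They are also pro-zero, by Lemma \ref{lm:conv}. Hence they vanish.
\end{proof}

From here until Theorem \ref{th:sphere}, all groups are localised at $p$. Fix $s\geq0$ and $b$, and put $a=2b-s$.

Let $K$ be a field of characteristic $0$. By \cite[Proposition 7.1, Corollaries 7.4, 7.5]{Spi20},
\begin{gather*}
\MGL_{i,j}(K)=0\ \text{ for }i<2j,\\
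\MGL_{2j,j}(K)=L_j,\qquad\MGL_{2j-1,j-1}(K)=K^\times\otimes L_j.
\end{gather*}
The last isomorphism sends $u\otimes c$ to $[u]c$. So the map $I^s\to\MGL\wedge I^s$ defines \emph{leading terms}
\[
\lambda\colon(I^s)_{a,b}(K)\to C^s_b,\qquad\lambda\colon(I^s)_{a-1,b-1}(K)\to K^\times\otimes C^s_b.
\]

The $p$-local motivic cohomology of $k$ is concentrated in bidegree $(0,0)$. So $\MGL_{*,*}(k)=L_*$, and the spectral sequence of the tower $\{I^n\}$ over $k$ has no differentials after $d_1$. It converges by Lemma \ref{lm:conv}. We obtain an isomorphism
\begin{equation}\label{eq:edge}
e\colon\one_{a,b}(k)\xrightarrow{\ \cong\ }\Ext^{s,2b};
\end{equation}
compare \cite[\S1.2]{BH}. Here $e(x)$ is the class of the leading term of any lift of $x$ to $I^s$.

Using Corollary \ref{cor:sph}, define the residue map
\[
\operatorname{res}=e\circ\theta_\pi^{-1}\circ\partial\colon\one_{a-1,b-1}(F)\to\Ext^{s,2b}.
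\]
In $\MGL$-cohomology the map $u\mapsto\partial[u]$ is additive, vanishes on $V^\times$, and sends $\pi$ to $\pm\theta_\pi$. Therefore, if $y$ lifts to $\tilde y\in(I^s)_{a-1,b-1}(F)$, then
\begin{equation}\label{eq:res}
\operatorname{res}(y)=\pm\bigl[(v\otimes1)\lambda(\tilde y)\bigr].
\end{equation}

\subsection{Realisation along a Galois element}
Let $K$ be a field of characteristic $0$. By \cite[Theorem 3.1]{Bac}, $p$-complete \'etale motivic spectra over $K$ are the same as $p$-complete hypersheaves of spectra on $K_{\et}$. This gives a symmetric monoidal realisation functor $\rho$ on $\SH(K)$ that preserves colimits. We use its standard properties; see \cite{Bac,ELSO}.
\begin{itemize}
\item For spectra defined over $\Q$, the stalk of $\rho$ is the $p$-completed Betti realisation. In particular the stalk of $\rho(\MGL)$ is $\MU^\wedge_p$, compatibly with $L_*$.
\item The stalk of $\rho(\mathbb G_m)$ is a $p$-complete circle with $\pi_1=\Z_p(1)$, and $[u]$ realises to the Kummer class of $u$.
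\item On $H\Z/p^r$, the functor $\rho$ induces the usual map from motivic to \'etale cohomology.
\end{itemize}

Fix a generator of $\Z_p(1)$, and let $\sigma\in\operatorname{Gal}(\overline K/K(\mu_{p^\infty}))$. The stalk together with the action of $\sigma$ is a functor $\rho_\sigma$ to local systems of $p$-complete spectra on the circle $B\Z$. The local system $\rho_\sigma(\mathbb G_m)$ is trivial, and we choose a trivialisation. This gives maps $E_{i,j}(K)\to\pi_i(\rho_\sigma(E)^{h\Z})$.

For a constant local system $X$ we have $\pi_i(X^{h\Z})=\pi_iX\oplus\pi_{i+1}X$. Let $\delta$ be the second projection. Then
\[
\delta\rho_\sigma[u]=\pm\kappa_\sigma(u),
\]
where $\kappa_\sigma\colon K^\times\to\Z_p$ is the Kummer character of $\sigma$ and the sign does not depend on $u$.

\begin{lemma}\label{lm:const}
The tower $\{\rho_\sigma(I^s)\}_s$ is isomorphic to the constant tower $\{(J^s)^\wedge_p\}_s$, compatibly with the above identification of the stalk of $\rho(\MGL)$.
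\end{lemma}
\begin{proof}
Let $\mathcal M=\rho_\sigma(\MGL)$, and let $\varphi\colon\MU\to\MU^\wedge_p$ be the map to its stalk. The elements of $L_*$ are defined over $K$, so $(\sigma-1)\varphi$ is zero on homotopy groups. The group
\[
[\MU,\MU^\wedge_p]=\operatorname{Hom}_{\MU_*}(\MU_*\MU,\pi_*\MU^\wedge_p)
\]
embeds in its rational analogue, where a map is determined by its effect on homotopy groups. Hence $(\sigma-1)\varphi=0$, and $\varphi$ lifts to a map $\MU\to\mathcal M^{h\Z}$.

This lift preserves the unit, because $\pi_1\MU^\wedge_p=0$ makes $\pi_0(\mathcal M^{h\Z})\to\pi_0\MU^\wedge_p$ injective. So the unit map of $\mathcal M$ is isomorphic to the constant map $\mathbb S^\wedge_p\to\MU^\wedge_p$. The tower depends only on the unit map.
\end{proof}

\subsection{The image of the residue map}

\begin{proposition}\label{prop:lower}
The image of $\operatorname{res}$ is contained in $P^{s,2b}$.
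\end{proposition}
\begin{proof}
We may assume that $s\geq1$ and that $p-1$ divides $b$. Since $p$ is odd, $\Ext^{s-1,2b-2}=0$.

Let $y\in\one_{a-1,b-1}(F)$. The groups $(\MGL\wedge I^j)_{a-1,b-1}(F)$ vanish for $j<s-1$, so $y$ lifts to $I^{s-1}$. The leading term of this lift is a cocycle in $C^{s-1}_{b-1}$, hence a coboundary. After changing the lift, we may assume that the leading term is zero. Then $y$ lifts to a class $\tilde y\in(I^s)_{a-1,b-1}(F)$. Write $\lambda(\tilde y)=\sum u_j\otimes c_j$.

By Lemma \ref{lm:Kum}, there is $\sigma\in\operatorname{Gal}(\overline F/F(\mu_{p^\infty}))$ with $\kappa_\sigma=v$. By Lemma \ref{lm:const}, the element
\[
\delta\rho_\sigma(\tilde y)\in\pi_a(J^s)\otimes\Z_p
\]
is defined. Its image in $C^s_b\otimes\Z_p$ is
\[
\delta\rho_\sigma\Bigl(\sum[u_j]c_j\Bigr)=\pm\sum v(u_j)c_j.
\]
So this cocycle lifts $p$-adically to $J^s$. As $\Ext^{s,2b}$ is finite, its class lies in $P^{s,2b}$. By \eqref{eq:res}, that class is $\pm\operatorname{res}(y)$.
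\end{proof}

\begin{lemma}\label{lm:cycl}
Let $s\geq1$ and $z\in P^{s,2b}$. Then there are $n\geq1$ and $w\in(I^s)_{a,b}(\Q(\mu_{p^n}))$ such that $\lambda(w)$ represents $z$.
\end{lemma}
\begin{proof}
By continuity, it suffices to find $w$ over $K=\Q(\mu_{p^\infty})$. This field is nonreal and has $p$-cohomological dimension at most $1$ \cite[II.3.3]{Ser}. Fix $r\geq1$. Let $\Phi_{i,j}(E)$ be the $i$-th homotopy group of the fibre of
\[
(\Sigma^{0,-j}E/p^r)(K)\to R\Gamma\bigl(K_{\et},\rho(\Sigma^{0,-j}E/p^r)\bigr).
\]

Step 1) \emph{$\Phi_{i,j}(I^q)=0$ for $i\geq2j-q-1$.}
By (R3), the map $H^{c,d}(K,\Z/p^r)\to H^c_{\et}(K,\mu_{p^r}^{\otimes d})$ is always injective, and it is bijective for $c\leq d$. Its target vanishes unless $c\in\{0,1\}$. So it is bijective for $c\leq2d$. This says that $\Phi_{i,j}(H\Z)=0$ for $i\geq2j-1$.

The same vanishing holds for $\MGL$. Indeed, it holds for the slices, and $\Phi_{i,j}(f_n\MGL)=0$ for $n\gg0$. The latter follows from (R1) and from the fact that $\rho(f_n\MGL)$ is $2n$-connective, by Example \ref{ex:even}(1).

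Hence $\Phi_{i,j}(\MGL\wedge I^n)=0$ for $i\geq2j-n-1$. In the stated range, $\Phi_{i,j}(I^N)\to\Phi_{i,j}(I^q)$ is therefore surjective for all $N\geq q$. The system $\{\Phi_{i,j}(I^N)\}_N$ is pro-zero, by Lemma \ref{lm:conv} and because $J^N$ is $N$-connective. This proves the vanishing.

Step 2) \emph{The map $(I^{s-1}/p^r)_{a+1,b}(K)\to\pi_{a+1}(J^{s-1}/p^r)$ is surjective.}
Step 1 with $(i,j,q)=(a,b,s-1)$ shows that the source surjects onto the corresponding \'etale group. By Lemma \ref{lm:const}, every element of $\operatorname{Gal}(\overline K/K)$ acts trivially on the target. Since the cohomological dimension is at most $1$, the descent spectral sequence shows that the \'etale group surjects onto the target.

Step 3) \emph{Construction of $w$.}
Choose $\tilde z\in\pi_aJ^s$ whose leading term represents $z$. The map $J\to\mathbb S$ is rationally null, so the image $\bar z\in\pi_aJ^{s-1}$ is torsion. Thus, for some $r$, it is the Bockstein of an element of $\pi_{a+1}(J^{s-1}/p^r)$. Lift this element by Step 2 and take the motivic Bockstein. We obtain $\bar w\in(I^{s-1})_{a,b}(K)$ with realisation $\bar z$.

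Since $(\MGL\wedge I^{s-1})_{a,b}(K)=0$, the class $\bar w$ lifts to some $w\in(I^s)_{a,b}(K)$. The realisation of $w$ and the class $\tilde z$ have the same image in $\pi_a(J^{s-1})\otimes\Z_p$. So their leading terms differ by a coboundary in $C^s_b\otimes\Z_p$, and $\lambda(w)$ represents $z$.
\end{proof}

\begin{proposition}\label{prop:upper}
Suppose that $v(p)$ is prime to $p$, or that $k$ is algebraically closed. Then the image of $\operatorname{res}$ contains $P^{s,2b}$.
\end{proposition}
\begin{proof}
For $s=0$, use the class $[\pi]$. For $s\geq1$, let $z\in P^{s,2b}$, and take $n$ and $w$ from Lemma \ref{lm:cycl}. Put $F'=F\otimes_\Q\Q(\mu_{p^n})$.

There is a unit $u$ of $F'$ such that $v(N_{F'/F}u)$ is prime to $p$. In the first case take $u=1-\zeta_{p^n}$, whose norm is $p$. In the second case all residue degrees are $1$, and we take $u$ to be a uniformiser at one place above $v$ and a unit at the others.

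The finite \'etale transfer is natural in the spectrum and satisfies the projection formula. On $\MGL_{-1,-1}$ it is the norm. So the class
\[
\tilde y=\operatorname{Tr}_{F'/F}([u]\cdot w)\in(I^s)_{a-1,b-1}(F)
\]
has leading term $N_{F'/F}(u)\otimes\lambda(w)$. By \eqref{eq:res}, the residue of its image in $\one_{a-1,b-1}(F)$ is a $p$-local unit times $z$.
\end{proof}

\subsection{The computation}

\begin{theorem}\label{th:sphere}
Let $p$ be odd and let $k$ be algebraic over $\F_p$. Assume that $v(p)$ is prime to $p$, or that $k$ is algebraically closed. Then the Gysin map induces isomorphisms
\[
\Ext^{s,2b}/P^{s,2b}\;\cong\;G_{2b-s-2,\,b-1}(V,\one)[\tfrac12]
\]
for all $s,b\in\Z$. By Proposition \ref{prop:DKO}, this determines all cohomology of the complexes \eqref{eq:Cous} for $\one[\frac12]$ on $\Spec V$.
\end{theorem}
\begin{proof}
Invert $2$, put $a=2b-s$, and write $G=G_{a-2,b-1}(V,\one)$. By Corollary \ref{cor:sph}(1) and Proposition \ref{prop:key}, $G$ is a quotient of
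\[
Q=\operatorname{coker}\bigl(\one_{a,b}(V^h)\to\one_{a,b}(k)\bigr).
\]
The isomorphism \eqref{eq:edge} also holds for $s<0$, where both sides are zero. It shows that $Q$ is torsion, since the class $1$ lifts. By Corollary \ref{cor:sph}(2), $Q$ has no $\ell$-torsion for odd $\ell\neq p$. So $G$ is a $p$-primary torsion group.

By the exact sequence of supports, $G=G_{(p)}$ is the cokernel of $\operatorname{res}$. Propositions \ref{prop:lower} and \ref{prop:upper} identify this cokernel with $\Ext^{s,2b}/P^{s,2b}$.
\end{proof}

\begin{example}
The first non-zero Adams--Novikov differential at an odd prime is Toda's differential on $\beta_{p/p}\in\Ext^{2,2b_0}$, where $b_0=p^2(p-1)$ \cite[\S4.4]{Rav}. So the map
\[
\one_{i,j}(\Z_{(p)})[\tfrac12]\to\one_{i,j}(\Q)[\tfrac12]
\]
is injective in all weights $j$ when $i<2b_0-4$. This range is sharp, since the kernel is non-zero for $(i,j)=(2b_0-4,\,b_0-1)$.
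\end{example}

\appendix

\section{A Kummer character equal to the valuation}\label{app:Kum}

\begin{lemma}\label{lm:Kum}
Let $p$ be odd. There is $\sigma\in\operatorname{Gal}(\overline F/F(\mu_{p^\infty}))$ such that $\kappa_\sigma(u)=v(u)$ for all $u\in F^\times$.
\end{lemma}
\begin{proof}
Put $F_\infty=F(\mu_{p^\infty})$ and $\Gamma=\operatorname{Gal}(F_\infty/F)\subset\Z_p^\times$. By inflation and restriction, the kernel of
\[
F^\times\otimes\Q_p/\Z_p\to F_\infty^\times\otimes\Q_p/\Z_p
\]
is $H^1(\Gamma,\mu_{p^\infty})$. This group is zero if $\Gamma$ is trivial. Otherwise $\Gamma$ has a topological generator $\gamma\neq1$, because $p$ is odd. Then $H^1(\Gamma,\mu_{p^\infty})$ embeds in $\mu_{p^\infty}/(\gamma-1)\mu_{p^\infty}=0$.

So $v\otimes1$ extends to a homomorphism $F_\infty^\times\otimes\Q_p/\Z_p\to\Q_p/\Z_p$. By Kummer theory, every such homomorphism is induced by an element of $\operatorname{Gal}(\overline F/F_\infty)$.
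\end{proof}

\end{document}
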